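\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inte}{int}

\title[Viterbo restriction and the telescope conjecture]{The Viterbo restriction functor and the failure of the telescope conjecture for wrapped Fukaya categories}
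\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sylvan proved that the Viterbo restriction functor for a Liouville embedding of one Weinstein domain into another is a homological epimorphism, and asked whether it is a localization up to summands. We show that it need not be. The sub-domain can be the cotangent bundle of any closed connected spin manifold of dimension at least six whose fundamental group has an infinite linear quotient, and its complement can be smoothly trivial. The kernel of restriction on modules is then a smashing sub-category that is not generated by compact objects. For tori we prove more: no functor at all exhibits the wrapped Fukaya category of the sub-domain as a localization up to summands, even after multiplying by cotangent bundles of circles and spheres.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

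\subsection{Restriction and localization}

Let $U_{0} \subset M_{0}$ be an inclusion of Liouville domains, with completions $U$ and $M$. Abouzaid and Seidel \cite{AS} defined a restriction functor to $\W(U)$ on the strongly exact Lagrangian submanifolds of $M$. Gao \cite{Gao} extends it to other Lagrangian submanifolds by means of Maurer-Cartan elements, and compares it with the functor of the graph correspondence. When $U_{0}$ is Weinstein, Ganatra, Pardon and Shende \cite{GPS} define a functor
\begin{equation}\label{eq:R}
R: \Perf \W(M) \to \Perf \W(U),
\end{equation}
which Sylvan \cite[Section 2]{Syl} identifies with that of \cite{AS} on strongly exact objects. Here $\Perf$ denotes the idempotent completion of the category of twisted complexes.

Once $R$ is defined, the basic question is whether it recovers $\W(U)$ from $\W(M)$, as restriction to a Zariski open set does for perfect complexes. If both $U_{0}$ and the cobordism $M_{0} \setminus \inte U_{0}$ are Weinstein, then $R$ is the quotient by the cocores of the cobordism \cite[Proposition 11.2]{GPS}. If $U_{0}$ and $M_{0}$ are only individually Weinstein, then $R$ is still a {\it homological epimorphism} \cite[Theorem 1.8]{Syl}. This means that its extension to all modules,
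\begin{equation}
R_{!}: \Mod \W(M) \to \Mod \W(U),
\end{equation}
has a fully faithful right adjoint. Sylvan asks whether in this case $R$ must be a localization up to summands \cite[Question 1.7]{Syl}, and expects that it need not be. For a neighborhood of a closed exact Lagrangian submanifold, he proposes the question as a weak form of the regular Lagrangian conjecture of Eliashberg, Ganatra and Lazarev \cite{EGL}.

\subsection{The failure of localization}

We answer the question in the negative, with cotangent bundles as sub-domains. Throughout, categories are $\Z$-graded and linear over an arbitrary field $\K$.

\begin{assumption}\label{ass}
The group $\pi$ contains an element $t$ whose images in the finite quotients of $\pi$ have unbounded order.
\end{assumption}

A finitely generated group satisfies this if it has an infinite linear quotient, because such a quotient is residually finite and is not a torsion group. Examples are the fundamental groups of closed manifolds with $b_{1} > 0$, and of closed hyperbolic manifolds.

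\begin{theorem}\label{thm:main}
Let $L$ be a closed connected spin manifold of dimension $n \ge 6$ such that $\pi = \pi_{1}(L)$ satisfies Assumption \ref{ass}. There is a Weinstein domain $M_{0}$ and an exact Lagrangian embedding $L \subset M_{0}$, with Weinstein neighborhood $U_{0}$, having the following properties.
\begin{enumerate}[label=(\roman*)]
\item The cobordism $M_{0} \setminus \inte U_{0}$ is diffeomorphic to $\partial U_{0} \times [0, 1]$.
\item $\W(M)$ is split-generated by a strongly exact Lagrangian disk $F$, which restricts to a cotangent fiber of $U = T^{*}L$.
\item Over every field there is an automorphism $x \in HW^{0}(F, F)$ with $R(x) = \id$, such that $x - \id$ does not factor through any object of $\ker R$.
\end{enumerate}
In particular, the Viterbo restriction functor \eqref{eq:R} is not a localization up to summands.
\end{theorem}

By (ii), any extension of the functor of \cite{AS} is determined on $\Perf \W(M)$ by its restriction to $F$. So it does not matter which extension is used.

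The {\it telescope conjecture} for a compactly generated category asserts that the kernel of every smashing localization is generated by compact objects.

\begin{corollary}\label{cor:telescope}
For these examples, $\ker R_{!}$ is a smashing sub-category of $\Mod \W(M)$ that is not generated by objects of $\Perf \W(M)$. Thus the telescope conjecture fails for the wrapped Fukaya category of a Weinstein domain.
\end{corollary}

If $b_{1}(L) > 0$, the obstruction is a property of the category $\W(M)$ alone.

\begin{theorem}\label{thm:abstract}
If $b_{1}(L) > 0$, the domain in Theorem \ref{thm:main} can be chosen so that the following holds. Let $Q$ and $L'$ be closed connected spin manifolds, with $\pi_{1}(L')$ virtually abelian; $Q$ may be a point. Then no exact functor
\[
\Perf \W(M \times T^{*}Q) \to \Perf \W(T^{*}L')
\]
is a localization up to summands.
\end{theorem}

Taking $L = T^{n}$, we find that the failure survives both taking products and killing the ambient fundamental group.

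\begin{corollary}\label{cor:stable}
Let $n \ge 6$.
\begin{enumerate}[label=(\roman*)]
\item There is a Weinstein manifold $M$ diffeomorphic to $T^{*}T^{n}$ and an exact Lagrangian torus $L \subset M$, such that $L \times Q \subset M \times T^{*}Q$ is not regular for any closed connected spin $Q$ with virtually abelian fundamental group.
\item There is a Liouville embedding of simply connected Weinstein domains of dimension $2n$ which is a homotopy equivalence, and whose Viterbo restriction functor is not a localization up to summands.
\end{enumerate}
\end{corollary}

\begin{remark}
Our method does not treat $n \le 5$, nor cotangent bundles of manifolds with finite fundamental group.
\end{remark}

\subsection{Perfect subgroups and acyclic cobordisms}

We obtain $M$ by attaching subcritical handles to $T^{*}N$, where $N$ is a closed manifold whose fundamental group maps onto $\pi$ with perfect kernel. The automorphism $x$ is an element of that kernel. The proof has an algebraic part and a geometric part.

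The algebraic part adapts Keller's counterexample to the telescope conjecture \cite{Kel}, which is based on the ideal generated by the iterated roots of a variable. Chuang and Lazarev \cite{CL} study homological epimorphisms of loop space algebras arising from plus constructions, and give a version of Keller's example for the classifying space of an abelian group. Frolov \cite{Fro} uses a skew Laurent extension of such an ideal to obtain a smooth category that is not compactly generated. We need a finitely presented group, and we get one by letting $t$ square the variable in the Steinberg relations. We detect $x$ using approximate representations in the rank metric, a device used by Elek and Szab\'o \cite{ES}.

The geometric part finds $L$ inside $M$. Surgery on $N$ along the handles gives an immersed copy of $L$. This is a version of Haug's antisurgery \cite{Haug}, written with the cusp generating family as in \cite{BST}. Its double points are the critical points of a Morse function on an acyclic cobordism, and the fundamental group prevents these from cancelling. A rotation of one symplectic plane near the double points changes the sign of one square in the function, after which the $s$-cobordism theorem removes them all. That adding a quadratic form can lower the number of critical points is known from stable Morse theory \cite{EG}, \cite{Dam}. The reason it works here is that acyclic maps are homotopy epimorphisms \cite{HH}.

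\subsection{Structure of the paper}

Section \ref{sec:algebra} proves two algebraic obstructions to localization. Section \ref{sec:topology} constructs the manifold $N$ and the acyclic cobordism. Section \ref{sec:lagrangian} constructs $M$ and the Lagrangian embedding of $L$. Section \ref{sec:proofs} lists the results we use from wrapped Floer theory and proves the statements above.

\section{Preliminaries in algebra}\label{sec:algebra}

\subsection{Localizations up to summands}

Gradings are cohomological, tensor products are derived, and an exact functor means a $\K$-linear $A_{\infty}$-functor of pretriangulated categories. Its kernel is the full sub-category of objects sent to zero.

\begin{definition}
An exact functor $\rho: \mathcal{C} \to \mathcal{D}$ is a localization up to summands if $\mathcal{C}/\ker \rho \to \mathcal{D}$ is fully faithful, and every object of $\mathcal{D}$ is a summand of an object in its image.
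\end{definition}

Such a functor has the following two properties, by the construction of the Verdier quotient.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} A morphism of $H^{0}\mathcal{C}$ killed by $\rho$ factors through an object of $\ker \rho$.
\item\label{L2} If an exact functor $\Phi$ on $\mathcal{C}$ vanishes on $\ker \rho$, then for each object $P$ the ring homomorphism $H^{0}\End(P) \to H^{0}\End(\Phi P)$ factors through $H^{0}\End(\rho P)$.
\end{enumerate}

For a connected space $N$ with base point $q$, put $\A_{N} = C_{-*}(\Omega_{q}N; \K)$. This dg algebra lives in non-positive degrees, so it maps to $H^{0}\A_{N} = \K[\pi_{1}N]$. Modules over $\K[\pi_{1}N]$ are regarded as $\A_{N}$-modules through this map. Objects of $\Perf \A_{N}$ are right modules.

\subsection{The group}

Given a group $\pi$ and an element $t$ of infinite order, let $\Gamma = \Gamma(\pi, t)$ be obtained from $\pi$ by adding six generators $x_{ij}$, for $1 \le i \neq j \le 3$, and six relations
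\begin{equation}\label{eq:relations}
t x_{ik} t^{-1} = x_{ij} x_{jk} x_{ij}^{-1} x_{jk}^{-1}, \qquad \{i, j, k\} = \{1, 2, 3\}.
\end{equation}
Setting all $x_{ij} = 1$ defines a retraction $p: \Gamma \to \pi$. We write $G$ for the group obtained when $\pi = \Z$ is generated by $t$. Then
\begin{equation}
\Gamma(\pi, t) = \pi *_{\langle t \rangle} G.
\end{equation}
If some homomorphism $\pi \to \Z$ sends $t$ to $1$, then $\Gamma$ surjects onto $G$.

\subsection{An approximate representation}

Suppose $(\pi, t)$ satisfies Assumption \ref{ass}. For each $m \ge 1$ choose a finite quotient $\Sigma_{m}$ of $\pi$ in which $t$ has order at least $m$. When $\pi = \Z$ we take $\Sigma_{m} = \Z/m$. Choose a function $\ell: \Sigma_{m} \to \Z_{\ge 0}$ such that
\begin{equation}\label{eq:ell}
\ell(t^{-1}\sigma) = \ell(\sigma) + 1
\end{equation}
for all but one element $\sigma$ of each orbit of $t$.

Let $z$ be a variable, and put
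\[
V_{m} = \bigoplus_{\sigma \in \Sigma_{m}} \K(z)^{3}.
\]
The group $\pi$ permutes the summands. Let $x_{ij}$ act on the summand $\sigma$ by the elementary matrix
\[
1 + z^{2^{\ell(\sigma)}} E_{ij}.
\]
This is a representation, defined over $\K[z]$, of the free product $\tilde{\Gamma}$ of $\pi$ with the free group on the $x_{ij}$. The commutator of $1 + aE_{ij}$ and $1 + aE_{jk}$ is $1 + a^{2}E_{ik}$. Hence \eqref{eq:relations} holds on each summand for which \eqref{eq:ell} holds. The remaining summands form a fraction at most $1/m$ of the total.

Call a sequence of integers {\it negligible} if it is $o(|\Sigma_{m}|)$. Sequences of endomorphisms of negligible rank form a two-sided ideal, and we set
\begin{equation}
\U = \Big( \prod_{m} \End_{\K(z)}(V_{m}) \Big) \Big/ \{\text{sequences of negligible rank}\}.
\end{equation}
The relations \eqref{eq:relations} hold in $\U$, so we have a homomorphism
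\[
\theta: \K[\Gamma] \to \U.
\]
Since $x_{12} - 1$ has rank $|\Sigma_{m}|$ on $V_{m}$,
\begin{equation}\label{eq:nonzero}
\theta(x_{12} - 1) \neq 0.
\end{equation}
Thus $\theta$ does not factor through $\K[\pi]$. Nevertheless, acyclicity passes from $\K[\pi]$ to $\U$.

\begin{lemma}\label{lem:acyclic}
Let $D$ be a perfect complex of right $\K[\Gamma]$-modules. If the dimension of $H^{i}(D \otimes_{\K[\Gamma]} \K[\Sigma_{m}])$ is negligible for every $i$, then $D \otimes_{\K[\Gamma]} \U$ is acyclic.
\end{lemma}
\begin{proof}
Replace $D$ by a bounded above complex of finitely generated free modules. Fix $i$, and let $b$ be the rank of $D^{i}$. Lift the matrices of the differentials into and out of $D^{i}$ to $\K[\tilde{\Gamma}]$. They give linear maps $\alpha_{m}$ into $V_{m}^{b}$ and $\beta_{m}$ out of $V_{m}^{b}$, and $\beta_{m}\alpha_{m}$ has negligible rank.

These maps have entries in $\K[z]$. At $z = 0$ they are the differentials of three copies of $D \otimes \K[\Sigma_{m}]$. Specialization does not increase rank, so
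\[
\dim \ker \beta_{m} - \rank \alpha_{m} \le 3 \dim H^{i}(D \otimes \K[\Sigma_{m}]).
\]
We also have $\dim(\im \alpha_{m} \cap \ker \beta_{m}) = \rank \alpha_{m} - \rank \beta_{m}\alpha_{m}$. Therefore $\im \alpha_{m} \cap \ker \beta_{m}$ has negligible codimension in $\ker \beta_{m}$.

A cocycle in $D^{i} \otimes \U = \U^{b}$ is represented by linear maps $\zeta_{m}: V_{m} \to V_{m}^{b}$ such that $\beta_{m}\zeta_{m}$ has negligible rank. By the previous paragraph, $\zeta_{m}$ maps a subspace of negligible codimension into $\im \alpha_{m}$. Lift $\zeta_{m}$ through $\alpha_{m}$ on this subspace, and extend the lift to a linear map $\xi_{m}$ on $V_{m}$. Then $\zeta_{m} - \alpha_{m}\xi_{m}$ has negligible rank, so the cocycle is a coboundary.
\end{proof}

This gives the first obstruction. We regard $x_{12} \in \K[\Gamma] = H^{0}\A_{N}$ as an automorphism of the free module $\A_{N}$.

\begin{proposition}\label{prop:first}
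Suppose $\pi_{1}N = \Gamma(\pi, t)$, where $(\pi, t)$ satisfies Assumption \ref{ass}. Then $x_{12} - 1$ does not factor through any $P \in \Perf \A_{N}$ with $P \otimes_{\A_{N}} \K[\pi] \simeq 0$.
\end{proposition}
\begin{proof}
For such a $P$ we have $P \otimes_{\A_{N}} \K[\Sigma_{m}] \simeq 0$ for all $m$. Lemma \ref{lem:acyclic}, applied to $D = P \otimes_{\A_{N}} \K[\Gamma]$, gives $P \otimes_{\A_{N}} \U \simeq 0$. A factorization through $P$ would therefore contradict \eqref{eq:nonzero}.
\end{proof}

\subsection{Polynomial identities}

The second obstruction makes no assumption on the functor. In this subsection $\pi = \Z$ and $\Gamma = G$.

\begin{lemma}\label{lem:free}
The algebra $\theta(\K[G])$ satisfies no polynomial identity.
\end{lemma}
\begin{proof}
Let $e = \theta((x_{12} - 1)(x_{21} - 1))$ and $\tau = \theta(t)$. The element $e$ acts on the summand $\sigma$ by $z^{2^{\ell(\sigma) + 1}}E_{11}$, and $\tau e = e^{2}\tau$ in $\U$. A word of length $r \ge 1$ in the two elements $e\tau$ and $e^{2}\tau$ has the form
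\[
e^{d_{0}}\tau \cdots e^{d_{r-1}}\tau = e^{d}\tau^{r}, \qquad d = \sum_{i} 2^{i}d_{i}, \quad d_{i} \in \{1, 2\}.
\]
The pair $(d, r)$ determines the word.

A non-trivial linear combination of words is therefore $\sum_{r \le r_{0}} f_{r}(e)\tau^{r}$, where the $f_{r}$ are polynomials over $\K$ and $f_{r_{0}} \neq 0$. On the first coordinates of the summands of $V_{m}$ it acts by a cyclic band matrix. The entries of its outermost diagonal are non-zero, since $z$ is transcendental. For $m > r_{0}$ it thus has an invertible triangular submatrix of size $m - r_{0}$, and its rank is not negligible. So $e\tau$ and $e^{2}\tau$ generate a free algebra.
\end{proof}

\begin{lemma}\label{lem:PI}
Let $L'$ be a connected space with finitely generated, virtually abelian fundamental group. Let $V \in \Perf \A_{L'}$ and $\Lambda = H^{0}\End(V)$. Then every matrix algebra over $\Lambda$ satisfies a polynomial identity.
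\end{lemma}
\begin{proof}
Write $\mathcal{B} = \A_{L'}$ and $\Lambda_{0} = H^{0}\End_{H^{0}\mathcal{B}}(V \otimes_{\mathcal{B}} H^{0}\mathcal{B})$. The group algebra $H^{0}\mathcal{B}$ is a finite module over a Noetherian central subalgebra. So are $\Lambda_{0}$ and its matrix algebras, which therefore satisfy polynomial identities. It suffices to show that the kernel $J$ of $\Lambda \to \Lambda_{0}$ is nilpotent, for then we can take a power of such an identity.

Let $\Lambda^{(i)} \subset \Lambda$ be the image of $H^{0}\hom(V, V \otimes_{\mathcal{B}} \tau^{\le -i}\mathcal{B})$. Then $\Lambda^{(0)} = \Lambda$, and $\Lambda^{(i)} = 0$ for large $i$ because $V$ is perfect. An element of $J$ induces the zero endomorphism of
\[
V \otimes_{\mathcal{B}} H^{-i}\mathcal{B} = (V \otimes_{\mathcal{B}} H^{0}\mathcal{B}) \otimes_{H^{0}\mathcal{B}} H^{-i}\mathcal{B}.
\]
The triangle of bimodules $\tau^{\le -i-1}\mathcal{B} \to \tau^{\le -i}\mathcal{B} \to H^{-i}\mathcal{B}[i]$ now gives $J\Lambda^{(i)} \subset \Lambda^{(i+1)}$.
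\end{proof}

\begin{proposition}\label{prop:second}
Suppose $\pi_{1}N$ surjects onto $G$, and let $L'$ be as in Lemma \ref{lem:PI}. Then no exact functor $\rho: \Perf \A_{N} \to \Perf \A_{L'}$ is a localization up to summands.
\end{proposition}
\begin{proof}
We first claim that, for $P \in \Perf \A_{N}$ and the trivial module $\K$,
\begin{equation}\label{eq:trivial}
P \otimes_{\A_{N}} \K \simeq 0 \quad \Longrightarrow \quad P \otimes_{\A_{N}} \U \simeq 0.
\end{equation}
Indeed, the cohomology of $P \otimes \K[t^{\pm 1}]$ is then a finitely generated $\K[t^{\pm 1}]$-module on which $t - 1$ is invertible. It is therefore finite-dimensional. The complex $P \otimes \K[\Z/m]$ is the cone of $t^{m} - 1$, so the dimension of its cohomology is bounded independently of $m$. Lemma \ref{lem:acyclic} proves the claim.

Now suppose $\rho$ is a localization up to summands. The functor $P \mapsto \rho(P) \otimes_{\A_{L'}} \K$ has the form $P \otimes_{\A_{N}} E$ for a left module $E$. The cohomology $W = H^{*}(E)$ is finite-dimensional. It is non-zero, since the image of $\rho$ split-generates.

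Identify left and right $\A_{N}$-modules with local systems of complexes on $N$. Then $P \otimes_{\A_{N}} E$ is the chain complex of $N$ with coefficients in the fiberwise tensor product $P \otimes_{\K} E$. The free module is the pushforward $q_{!}\K$ from the base point, and $q_{!}\K \otimes_{\K} E \simeq q_{!}(E_{q})$ is a finite sum of its shifts. Hence $P \otimes_{\K} E$ is perfect whenever $P$ is.

Applying \eqref{eq:trivial} to $P \otimes_{\K} E$, we see that
\[
\Phi(P) = P \otimes_{\A_{N}} (E \otimes_{\K} \U)
\]
vanishes on $\ker \rho$. By \ref{L2}, the diagonal action of $\K[\pi_{1}N]$ on $H^{*}\Phi(\A_{N}) = W \otimes \U$ factors through $\Lambda = H^{0}\End(\rho\A_{N})$. Its diagonal action on $W^{*} \otimes W \otimes \U$ then factors through the matrix algebra $\End(W^{*}) \otimes \Lambda$.

The evaluation map $W^{*} \otimes W \to \K$ is equivariant and onto, so $\U$ is a quotient of this representation. It follows that $\theta(\K[G])$ is a quotient of a subalgebra of $\End(W^{*}) \otimes \Lambda$. This contradicts Lemmas \ref{lem:free} and \ref{lem:PI}.
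\end{proof}

\section{Surgery along an acyclic cobordism}\label{sec:topology}

From now on $n \ge 6$, and $L$, $\pi$ and $t$ are as in Theorem \ref{thm:main}.

\subsection{The cobordism}

Let $Y$ be the presentation complex of $G$ given by \eqref{eq:relations}. It contains the circle corresponding to $t$. Take coefficients in $\Z[t^{\pm 1}]$ through $p$. The cellular complex of the pair $(Y, S^{1})$ is then
\[
\Z[t^{\pm 1}]^{6} \xrightarrow{\ t\ } \Z[t^{\pm 1}]^{6},
\]
because the commutators contribute zero. It is acyclic. So the retraction $Y \to S^{1}$ inducing $p$ is an isomorphism on homology with these coefficients.

Let $T = S^{1} \times D^{n-2}$. As $\dim T \ge 5$, general position gives an embedding of $Y$ in the interior of $T$ in the homotopy class of this retraction. Let $\nu$ be a smooth regular neighborhood of $Y$, and put
\begin{equation}
C = T \setminus \inte \nu, \qquad B = \partial \nu, \qquad B' = \partial T.
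\end{equation}

\begin{lemma}\label{lem:C}
The manifolds $B$, $B'$ and $C$ are connected, and:
\begin{enumerate}[label=(\roman*)]
\item the map $\pi_{1}B \to \pi_{1}C$ is $p: G \to \Z$;
\item $H_{*}(C, B; \Z[t^{\pm 1}]) = 0$;
\item $B' \to C$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $B \simeq \nu \setminus Y$ and $C \simeq T \setminus Y$, and $Y$ has codimension at least three. This proves connectedness and (i). By excision the group in (ii) is $H_{*}(T, \nu; \Z[t^{\pm 1}])$, which vanishes. The corresponding finite free complex is contractible, so Poincar\'e-Lefschetz duality gives $H_{*}(C, B'; \Z[t^{\pm 1}]) = 0$. Since $B' = S^{1} \times S^{n-3} \to C$ is an isomorphism on $\pi_{1}$, (iii) follows.
\end{proof}

\subsection{The manifold $N$}

If an $n$-manifold contains $B \times D^{2}$, {\it surgery along $C$} will mean replacing $B \times D^{2}$ by
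\begin{equation}
S = (C \times S^{1}) \cup_{B' \times S^{1}} (B' \times D^{2}),
\end{equation}
which has the same boundary $B \times S^{1}$. By Lemma \ref{lem:C}(iii), $S$ deformation retracts to $B' \times D^{2}$. Hence the projection $S \to C$ is a homotopy equivalence.

Consider
\[
N_{0} = \partial(\nu \times D^{2}) = (\nu \times S^{1}) \cup (B \times D^{2}).
\]
It is stably parallelizable and has fundamental group $G$. Surgery along $C$ turns it into
\[
(T \times S^{1}) \cup (\partial T \times D^{2}) = S^{1} \times S^{n-1}.
\]
Choose embedded circles $\gamma \subset \inte \nu \times \{1\} \subset N_{0}$ and $\gamma_{L} \subset L$, both representing $t$. Remove tubular neighborhoods of the two circles, and glue the complements by an orientation-reversing linear isomorphism of normal sphere bundles. Call the result $N$, and put
\[
O = N \setminus (B \times \inte D^{2}).
\]

\begin{lemma}\label{lem:N}
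The manifold $N$ is closed, connected and spin, and $\pi_{1}N = \Gamma(\pi, t)$. Surgery along $C$ turns it into a manifold $O \cup S$ diffeomorphic to $L$. The set $O$ is connected, and $\pi_{1}O \to \pi_{1}L$ is onto.
\end{lemma}
\begin{proof}
Van Kampen's theorem gives $\pi_{1}N = \pi *_{\langle t \rangle} G$. Since $\gamma$ is non-zero in $H_{1}(N_{0}; \Z/2)$, both spin structures on its neighborhood extend over $N_{0}$. So $N$ is spin.

After the surgery, $\gamma$ generates $\pi_{1}(S^{1} \times S^{n-1})$, so it is isotopic to the standard circle. The complement of its tubular neighborhood is then $S^{1} \times D^{n-1}$. This is glued to the complement of $\gamma_{L}$ by a linear bundle map, and the result is $L$. Finally, $O$ is the union of two intersecting connected sets, one of which is the complement of a tubular neighborhood of $\gamma_{L}$ in $L$.
\end{proof}

\subsection{A function without critical points}

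Attach infinite collars to both ends of $C$, obtaining $\hat{C}$. Choose a proper Morse function $h: \hat{C} \to \R$ such that
\[
C = h^{-1}[-6, 0], \qquad B = h^{-1}(0), \qquad B' = h^{-1}(-6),
\]
with all critical values in $(-3, -2)$. Identify $h^{-1}[-1, \infty)$ with $B \times [-1, \infty)$, so that $h$ is the second coordinate $s$.

The function $h$ must have critical points, because $\pi_{1}B \neq \pi_{1}B'$. Adding one positive square removes this obstruction.

\begin{lemma}\label{lem:H}
There is a smooth function $H$ on $\hat{C} \times \R$ with no critical points, which equals $h(c) + v^{2}/2$ outside $h^{-1}[-4, -2] \times [-2, 2]$.
\end{lemma}
\begin{proof}
Put $g(c, v) = h(c) + v^{2}/2$ and $C_{1} = h^{-1}[-4, -2] \cong C$. Consider the compact $n$-manifold with corners
\[
Z = \{ h \ge -4, \ -3 \le g \le -2 \} \subset C_{1} \times [-2, 2].
\]
It contains all critical points of $g$ in its interior. It is a cobordism from $Z_{-} = Z \cap \{g = -3\}$ to $Z_{+} = Z \cap \{g = -2\}$. Its side $\{h = -4\}$ consists of two copies of $B' \times [-3, -2]$, on which $g$ is the projection. We show that $Z$ is an $h$-cobordism.

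Scaling $v$ retracts $\{h \ge -4,\ g \le -2\}$ onto $C_{1}$. This set is the union of $Z$ with $\{h \ge -4,\ g \le -3\}$. The latter is the product of $B'$ with a half-disk, and it retracts onto its intersection $Z_{-}$ with $Z$. Hence the projection $Z \to C_{1}$ is a homotopy equivalence.

The end $Z_{-}$ is the product of $B'$ with an interval. By Lemma \ref{lem:C}(iii), $Z_{-} \to Z$ is a homotopy equivalence.

The end $Z_{+}$ consists of the two graphs $v = \pm\sqrt{2(-2 - h)}$ over $C_{1}$, which meet along $h = -2$. So $Z_{+} \cong C \cup_{B} C$, and its projection to $C_{1}$ is the fold map. Since $\pi_{1}B \to \pi_{1}C$ is onto, the inclusion of either copy of $C$ in $Z_{+}$ is an isomorphism on $\pi_{1}$. Moreover
\[
H_{*}(Z_{+}, C; \Z[t^{\pm 1}]) = H_{*}(C, B; \Z[t^{\pm 1}]) = 0.
\]
So this inclusion is a homotopy equivalence. Therefore so are the fold map and $Z_{+} \to Z$.

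The Whitehead group of $\pi_{1}Z = \Z$ vanishes, and $\dim Z \ge 6$. By the $s$-cobordism theorem relative to the side (see \cite{Mil}), $Z \cong Z_{-} \times [-3, -2]$. By uniqueness of collars we may assume that the second coordinate equals $g$ near $\partial Z$. Define $H$ to be that coordinate on $Z$, and $g$ elsewhere.
\end{proof}

\section{Constructing the Lagrangian submanifold}\label{sec:lagrangian}

\subsection{The local model}

Let $\varrho: \hat{C} \to \R$ be smooth, with $0$ as a regular value. The generating family $\eta^{3}/3 - (\varrho(c) - y^{2})\eta$ on $\hat{C} \times \R_{y}$ has fiber-critical set
\[
S_{\varrho} = \{ (c, \eta, y) : \eta^{2} + y^{2} = \varrho(c) \}.
\]
It defines the Lagrangian immersion
\begin{equation}\label{eq:iota}
\iota_{\varrho}: S_{\varrho} \to T^{*}\hat{C} \times T^{*}\R, \qquad \iota_{\varrho}(c, \eta, y) = (c, -\eta\, d\varrho_{c};\ y, 2y\eta).
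\end{equation}
Two distinct points with the same image are $(c, \pm\eta, y)$ with $\eta \neq 0$, and then $y = 0$ and $d\varrho_{c} = 0$. So the double points correspond to the critical points of $\varrho$ with positive value. Over the region $y^{2} < \varrho(c)$, the image consists of the graphs of $\pm df$, where
\begin{equation}\label{eq:f}
f(c, y) = \tfrac{2}{3}\big(\varrho(c) - y^{2}\big)^{3/2}.
\end{equation}

For $\varrho = h$, the map $\iota_{h}$ is an embedding of $S_{h} \cong B \times \R^{2}$, with coordinates $(b, \eta, y)$ and $s = \eta^{2} + y^{2}$. We use the same coordinates on $B \times D^{2} \subset N$.

\subsection{The Weinstein manifold}

We regard $C = C \times \{0\}$ as a subset of the zero section of $T^{*}(\hat{C} \times \R)$.

\begin{lemma}\label{lem:M}
There is a Weinstein manifold $(M, \lambda)$, obtained from $T^{*}N$ by attaching subcritical handles over a small neighborhood of $B \times \{0\}$, and a symplectic embedding $j: \mathcal{N} \to M$ of a neighborhood $\mathcal{N}$ of $C$ in $T^{*}(\hat{C} \times \R)$, such that:
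\begin{enumerate}[label=(\roman*)]
\item $j^{-1}(N) = \mathcal{N} \cap \iota_{h}(S_{h})$, and $j \circ \iota_{h}(b, \eta, y) = (b, \eta, y)$;
\item $j(\mathcal{N})$ is disjoint from $T^{*}N|_{O}$;
\item the inclusion $N \cup_{B} j(C) \to M$ is a simple homotopy equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
On $T^{*}(B \times D^{2}) \subset T^{*}N$, define $\Psi$ to be the identity on $T^{*}B$ times
\begin{equation}
(\eta, p_{\eta};\ y, p_{y}) \mapsto \big(s = p_{\eta} + \eta^{2} + y^{2},\ p_{s} = -\eta;\ y,\ p_{y} + 2y\eta\big).
\end{equation}
It is symplectic, because
\[
-d\eta \wedge (dp_{\eta} + 2y\,dy) + (dp_{y} + 2y\,d\eta) \wedge dy = dp_{\eta} \wedge d\eta + dp_{y} \wedge dy.
\]
On the zero section of $T^{*}N$ it equals $\iota_{h}$. It takes the conormal bundle $\Omega_{0}$ of the hypersurface $\{\eta = 0\}$ to the zero section of $T^{*}(B \times \R_{s} \times \R_{y})$. Thus $\Psi^{-1}$ is a Weinstein chart for the conical Lagrangian $\Omega_{0}$.

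Use a metric on $N$ which is a product on $B \times D^{2}$. The slice $\{y = 0,\ -1 \le p_{\eta} \le 0\}$ of $\Omega_{0}$ is the collar $B \times [-1, 0]$ of $C$. It ends on the unit cotangent bundle, as the hypersurface $y = 0$ in the Legendrian $\Omega_{0} \cap \{p_{\eta} = -1\}$. The rest of $C$ is built from this collar by handles of indices between $1$ and $n - 2$, since $C$ is connected and both of its ends are non-empty.

We realize these handles one at a time by coupled handle attachments \cite[Section 2]{EGL}. The attaching sphere of a $k$-handle of $C$, with its framing extended by $\partial_{y}$, is a framed sphere in the Legendrian. The Legendrian neighborhood theorem identifies its neighborhood with the attaching region of a Weinstein $k$-handle in $T^{*}\R^{k} \times T^{*}\R^{n-k}$, so that the Legendrian becomes the boundary of $\R^{k} \times \R^{n-k}$. Attaching the handle extends the Lagrangian by $\R^{k} \times \R^{n-k}$, and its two-sided hypersurface $y = 0$ by $\R^{k} \times \R^{n-k-1}$. The extended Lagrangian again has Legendrian boundary, so we can continue.

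Let $M$ be the completion of the result. It contains $C$, meeting $N$ only along $B$, as a two-sided hypersurface in a Lagrangian $\Omega$ that extends $\Omega_{0}$. The handles of $M$ relative to $T^{*}N$ have the same cores as those of $(C, B)$, which proves (iii).

Identify a neighborhood of $C$ in $\Omega$ with a neighborhood of $C$ in $\hat{C} \times \R$, using $\Psi$ near $B$. By the relative Lagrangian neighborhood theorem, the germ of $\Psi^{-1}$ along $B$ extends to a Weinstein chart $j$ along $C$. Properties (i) and (ii) hold once $\mathcal{N}$ is small enough.
\end{proof}

We take $\mathcal{N}$ to be an open disk bundle over a slight extension of $C$ in $\hat{C}$, and identify it with its image.

\subsection{An immersed copy of $L$}

We use two parameters $0 < \epsilon \ll \delta \ll 1$, with $\delta$ chosen first. Put $a_{0} = \frac{2}{3}(\delta/2)^{3/2}$. For small $\epsilon$ there is a smooth function $\beta: \R \to \R$ with $0 < \beta' \le 2$ such that
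\begin{equation}\label{eq:beta}
\beta(-6) = 0, \qquad \tfrac{2}{3}\beta(r)^{3/2} = a_{0} + \epsilon r \ \text{ on } [-5, -1], \qquad \beta(r) = r \ \text{ for } r \ge \delta.
\end{equation}
Set $\varrho = \beta \circ h$.

The part of $S_{\varrho}$ over $\{h \le \delta\}$ is a family of circles over $h^{-1}[-6, \delta] \cong C$, which shrink to points over $B'$. It is therefore a copy of $S$. On it we have $|\eta|, |y| \le \sqrt{\delta}$ and $|d\varrho| \le 2|dh|$. By \eqref{eq:iota}, its image lies in $\mathcal{N}$ for small $\delta$, uniformly in $\epsilon$. The same is true of the part of $S_{h}$ over $\{h \le \delta\}$, which is $B \times D^{2}(\sqrt{\delta})$. Fix such a $\delta$.

Over $\{h \ge \delta\}$ the maps $\iota_{\varrho}$ and $\iota_{h}$ coincide. We may thus replace $B \times D^{2}(\sqrt{\delta}) \subset N$ by $\iota_{\varrho}(S)$. By Lemma \ref{lem:N}, this gives a Lagrangian immersion of $L$ in $M$. By Lemma \ref{lem:M}(i), the new piece meets the rest of $N$ only along its boundary. So the only double points are those at $y = 0$ over the critical points of $h$.

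\subsection{Removing the double points}

\begin{proposition}\label{prop:embedding}
For small $\epsilon$, this immersion can be changed inside $\mathcal{N}$ to a Lagrangian embedding of $L$, without changing the projection of $S$ to $\hat{C}$.
\end{proposition}
\begin{proof}
Let $C_{2} = h^{-1}(-5, -1)$. By \eqref{eq:f} and \eqref{eq:beta}, $f(c, 0) = a_{0} + \epsilon h(c)$ on $C_{2}$. Define
\[
u(c, y) = \operatorname{sign}(y)\sqrt{2\big(f(c, 0) - f(c, y)\big)}.
\]
The expression under the root is $y^{2}$ times a smooth positive function, and it increases with $|y|$. So $(c, y) \mapsto (c, u)$ is a diffeomorphism from $\{c \in C_{2},\ y^{2} < \varrho(c)\}$ to $\{c \in C_{2},\ u^{2} < 2f(c, 0)\}$. In the new coordinates
\[
f = a_{0} + \epsilon h(c) - u^{2}/2.
\]

For small $\epsilon$ the cotangent lift of this diffeomorphism gives a chart
\[
\mathcal{V} = T^{*}C_{2} \times \{ (u, p_{u}) : u^{2} < a_{0} \},
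\]
which contains all the double points. The immersed Lagrangian meets $\mathcal{V} \cap \mathcal{N}$ in exactly two sheets, namely
\[
\operatorname{graph}(\pm\epsilon\, dh) \times \{ p_{u} = \mp u \}.
\]

Now rotate the last plane by setting $w = p_{u}$ and $p_{w} = -u$. This change of coordinates is symplectic. The chart becomes $\{p_{w}^{2} < a_{0}\}$, and the two sheets become the graphs of
\begin{equation}\label{eq:rotated}
\pm d\big( \epsilon h(c) + w^{2}/2 \big), \qquad c \in C_{2}, \quad w^{2} < a_{0}.
\end{equation}
The square now has a positive sign, so Lemma \ref{lem:H} applies. Put
\[
H_{\epsilon}(c, w) = \epsilon H(c, w/\sqrt{\epsilon}).
\]
This function has no critical points. It equals $\epsilon h + w^{2}/2$ outside the compact set $h^{-1}[-4, -2] \times \{|w| \le 2\sqrt{\epsilon}\}$. On that set $\partial_{w}H_{\epsilon} = O(\sqrt{\epsilon})$ and $d_{c}H_{\epsilon} = O(\epsilon)$.

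Replace the sheets \eqref{eq:rotated} by the graphs of $\pm dH_{\epsilon}$. As $\epsilon \to 0$ with $\delta$ fixed, the coordinate change converges smoothly near $y = 0$, and the modified parts shrink to a compact subset of $C_{2}$. So they lie in $\mathcal{V} \cap \mathcal{N}$ for small $\epsilon$, and meet no other part of the Lagrangian. Each graph is embedded, and the two graphs are disjoint because $dH_{\epsilon}$ never vanishes.
\end{proof}

\subsection{The sub-domain}\label{sec:subdomain}

We now write $L \subset M$ for this embedded Lagrangian. It agrees with $N$ near $O$, and $L \cap T^{*}N|_{O} = O$. The form $\lambda$ vanishes on $O$, and $H_{1}(O) \to H_{1}(L)$ is onto by Lemma \ref{lem:N}. Hence $L$ is exact.

Choose a thin Weinstein neighborhood $U_{0}$ of $L$ whose chart is the identity over a neighborhood of $O$. On $U_{0}$ we have $\lambda - \lambda_{\mathrm{can}} = d\phi$. Since $O$ is connected, we can take $\phi = 0$ over that neighborhood. Extend $\phi$ to a compactly supported function on $M$ which vanishes near $T^{*}N|_{O}$, and put
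\[
\lambda' = \lambda - d\phi.
\]
Let $M_{0} \subset M$ be a large Weinstein domain containing $U_{0}$ and the support of $\phi$ in its interior. Then $U_{0}$ is a Liouville sub-domain of $(M_{0}, \lambda')$, with completion $U = T^{*}L$.

\begin{lemma}\label{lem:product}
The inclusion $L \to M_{0}$ is a simple homotopy equivalence, and $\pi_{1}N \to \pi_{1}M_{0}$ is $p: \Gamma \to \pi$. The cobordism $M_{0} \setminus \inte U_{0}$ is smoothly a product.
\end{lemma}
\begin{proof}
The space $N \cup_{B} C$ is the union of $O$ with the mapping cylinder of $B \times S^{1} \to C$. The homotopy equivalence $S \to C$ is simple, as $\pi_{1}C = \Z$. By the sum formula for torsion, it glues with the identity of $O$ to a simple homotopy equivalence $L = O \cup S \to N \cup_{B} C$. The composition of this map with $N \cup_{B} C \to M_{0}$ is homotopic to the inclusion of $L$, because $\mathcal{N}$ retracts to $C$. Lemma \ref{lem:M}(iii) gives the first claim. The second follows from Lemma \ref{lem:C}(i) and van Kampen's theorem.

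Let $W_{0} = M_{0} \setminus \inte U_{0}$. Both $L$ and the skeleton of $M_{0}$ have codimension at least three. So the inclusions of $\partial U_{0}$, $W_{0}$ and $\partial M_{0}$ in $M_{0}$ are isomorphisms on $\pi_{1}$. By excision with coefficients in $\Z[\pi]$, the map $\partial U_{0} \to W_{0}$ is a simple homotopy equivalence. By duality, $\partial M_{0} \to W_{0}$ is a homotopy equivalence. The $s$-cobordism theorem finishes the proof.
\end{proof}

The canonical grading of $T^{*}N$ extends uniquely to $M$, because $H^{*}(M, N; \Z) = H^{*}(C, B; \Z) = 0$. Its restriction to $U$ agrees with the canonical grading of $T^{*}L$ over $O$. The two gradings therefore agree on $U$, since $H^{1}(L; \Z) \to H^{1}(O; \Z)$ is injective. We use this grading and the trivial background class.

\section{The Viterbo restriction functor}\label{sec:proofs}

\subsection{Input from wrapped Floer theory}

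We use the following results.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} For a closed connected spin manifold $N$, a cotangent fiber generates $\W(T^{*}N)$, and its endomorphism algebra is quasi-isomorphic to $\A_{N}$ \cite{Ab1}, \cite{Ab2}. The quasi-isomorphism matches homotopy classes of chords with components of the loop space.

\item\label{W2} If a sub-domain and its complementary cobordism are both Weinstein, then restriction is a localization up to summands, with kernel split-generated by the Lagrangian cocores of the cobordism \cite[Proposition 11.2]{GPS}. For a subcritical cobordism it is therefore an equivalence; see also \cite{Irie}, \cite{CDGG}.

\item\label{W3} For Weinstein manifolds, $\Perf \W(M_{1} \times M_{2}) \simeq \Perf(\W(M_{1}) \otimes \W(M_{2}))$ \cite{GPS}.

\item\label{W4} On a Lagrangian $F$ along which the Liouville form vanishes, restriction is given by the functor of \cite{AS}, by \cite[Section 2]{Syl}. It sends $F$ to the completion of its intersection with the sub-domain. Its linear term counts chains of strips in $M$ with boundary on $F$, so it preserves the homotopy class of a chord in $(M, F)$.
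\end{enumerate}

Choose $q$ in the interior of $O$, and let $F = T_{q}^{*}N \subset M$. Both $\lambda$ and $\lambda'$ vanish on $F$. They have the same differential, and they agree near $F$ and at infinity, so they define the same algebra $CW^{*}(F, F)$. By \ref{W1}, \ref{W2} and \ref{W4}, restriction to $T^{*}N$ gives an equivalence
\begin{equation}\label{eq:WM}
\Perf \W(M) \simeq \Perf \A_{N}, \qquad F \mapsto \A_{N}.
\end{equation}
In particular $HW^{0}(F, F) = \K[\Gamma]$. As $F$ is contractible, this algebra is graded by $\pi_{1}M = \pi$. By \ref{W4} and Lemma \ref{lem:product}, the element $g \in \Gamma$ has degree $p(g)$.

\subsection{The failure of localization}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is Lemma \ref{lem:product}. The disk $F$ meets $U_{0}$ in the cotangent fiber of $L$ at $q$, so (ii) follows from \eqref{eq:WM}.

For (iii), \ref{W1} and \ref{W4} identify $R$ with extension of scalars along an $A_{\infty}$-homomorphism $\A_{N} \to \A_{L}$. On $H^{0}$ this is a homomorphism of $\pi$-graded algebras $\K[\Gamma] \to \K[\pi]$. Each graded piece of $\K[\pi]$ is one-dimensional, so
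\[
H^{0}R(g) = \chi(g)\, p(g)
\]
for a character $\chi: \Gamma \to \K^{\times}$. By \eqref{eq:relations}, each $x_{ij}$ is conjugate to a commutator. Hence $\chi(x_{ij}) = 1$, and $\chi$ factors through $\pi$. In particular, $x = x_{12}$ satisfies $R(x) = \id$.

Compose $\A_{L} \to \K[\pi]$ with the automorphism $g \mapsto \chi(g)^{-1}g$ of $\K[\pi]$. The resulting map $\A_{N} \to \A_{L} \to \K[\pi]$ induces $p$ on $H^{0}$. A homomorphism from a non-positively graded algebra to an algebra in degree zero is determined by its effect on $H^{0}$. Therefore
\[
P \otimes_{\A_{N}} \K[\pi] \simeq R(P) \otimes_{\A_{L}} \K[\pi],
\]
and this vanishes for $P \in \ker R$. By Proposition \ref{prop:first}, $x - \id$ factors through no object of $\ker R$. Since $R$ kills $x - \id$, property \ref{L1} fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:telescope}]
The right adjoint of $R_{!}$ is restriction of modules, which preserves direct sums. It is fully faithful by \cite[Theorem 1.8]{Syl}. So $R_{!}$ is a smashing localization. Suppose its kernel were generated by objects of $\Perf \W(M)$. By the localization theorem of Neeman and Thomason \cite[Theorem 2.1]{Nee}, the induced functor on compact objects would be a localization up to summands. That functor is $R$, contradicting Theorem \ref{thm:main}.
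\end{proof}

\subsection{Products and simply connected domains}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Choose a surjection $\pi \to \Z$, and carry out the construction with an element $t$ mapping to $1$. Then $\pi_{1}(N \times Q)$ surjects onto $G$. By \ref{W1}, \ref{W2} and \ref{W3},
\[
\Perf \W(M \times T^{*}Q) \simeq \Perf \A_{N \times Q}, \qquad \Perf \W(T^{*}L') \simeq \Perf \A_{L'}.
\]
The theorem follows from Proposition \ref{prop:second}.
\end{proof}

This proof uses neither \ref{W4} nor any description of the functor $R$.

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Let $L = T^{n}$, and take $M$ from Theorem \ref{thm:abstract}. It is diffeomorphic to $T^{*}T^{n}$ by Lemma \ref{lem:product}.

Suppose $L \times Q$ were regular. After a Weinstein homotopy, $M \times T^{*}Q$ would be obtained from $T^{*}(L \times Q)$ by attaching a Weinstein cobordism \cite[Section 2]{EGL}. Then \ref{W2} would contradict Theorem \ref{thm:abstract} with $L' = L \times Q$. This proves (i).

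For (ii), choose disjoint embedded loops in the interior of $O$ whose classes generate $\pi_{1}L$. Lift them by unit conormals to isotropic circles in $\partial U_{0}$. Over $O$ the form $\lambda'$ is the canonical one, so the Liouville flow carries these circles to isotropic circles in $\partial M_{0}$. Attach Weinstein $2$-handles to $M_{0}$ along the latter, with framings for which the grading extends, and call the result $M_{0}'$.

Extend the core disks by the backward Liouville flow until they reach $\partial U_{0}$. A standard neighborhood $U_{0}'$ of the union of $U_{0}$ with these disks is a Liouville sub-domain of $M_{0}'$, obtained from $U_{0}$ by attaching Weinstein $2$-handles. The inclusion $U_{0}' \subset M_{0}'$ is a homotopy equivalence of simply connected domains. The handles are subcritical, so by \ref{W2} they change neither category. Theorem \ref{thm:abstract}, with $Q$ a point and $L' = T^{n}$, shows that the Viterbo restriction functor of this inclusion is not a localization up to summands.
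\end{proof}

\end{document}
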